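\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=220mm,textwidth=150mm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theon}{Theorem}
\renewcommand{\thetheon}{\Alph{theon}}
\newtheorem{corn}[theon]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\X{{\mathcal X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\title{Weak approximation on a K3 surface in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

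\begin{document}
\maketitle

\begin{abstract}
Let $p\geq 5$ be a prime. Let $X$ be the generic supersingular Kummer surface, that is, the Kummer surface of the Moret-Bailly abelian surface over $k=\F_{p^2}(t)$. We prove that $X$ satisfies weak approximation, with no place excluded. In fact, a single orbit of $\Aut(X)$ in $X(k)$ is dense in the space of adelic points. In particular, the function field analogue of Skorobogatov's conjecture holds for $X$.
\end{abstract}

\section*{Introduction}

A smooth projective variety $X$ over a global field $k$ satisfies {\em weak approximation} if $X(k)$ is dense in $X({\bf A}_k)=\prod_vX(k_v)$. The closure of $X(k)$ always lies in the Brauer--Manin set $X({\bf A}_k)^{\Br}$. Skorobogatov conjectured that the two sets coincide for K3 surfaces over number fields \cite{Sk}.

For the Hasse principle, unconditional cases of the conjecture were recently obtained in \cite{CTS}. For approximation, Swinnerton-Dyer \cite{SD} and Pannekoek \cite{Pa} found K3 surfaces over $\Q$ whose rational points are $\ell$-adically dense for certain primes $\ell$. Konstantinou, Navone and Spencer \cite{KNS} have now found Kummer surfaces for which this holds for almost every $\ell$, and in one case for every $\ell$, one prime at a time. For other Kummer surfaces they obtain simultaneous density at a specially constructed infinite set of primes.

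Over global function fields, attention has focused on supersingular K3 surfaces, whose geometric Brauer group is unipotent. Lazda and Skorobogatov \cite{LS} show that for such a surface almost every place is potentially relevant to the Brauer--Manin obstruction. Valloni proved that after a purely inseparable extension of the ground field, the closure of the rational points has measure zero at every place \cite[Theorem 1.2]{V1}. He also showed that the analogue of the conjecture fails for a constant supersingular K3 surface in characteristic $2$ \cite{V2}. On the other hand, \cite[\S5]{LS} contains supersingular K3 surfaces of Artin invariant $2$ whose Brauer--Manin set is open. This leaves a basic question: does any K3 surface over a global function field have as many rational points as the conjecture predicts?

We answer this question positively in every characteristic $p\geq5$. Let $E$ be a supersingular elliptic curve over $\F_p$, and let $k=\F_{p^2}(t)$. The Frobenius kernel of $E^2$ is $\alpha_p\times\alpha_p$. Following Moret-Bailly \cite{MB}, put
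\[A=E_k^2/(1,t)\alpha_p,\]
and let $X$ be the Kummer surface of $A$. It is a non-isotrivial supersingular K3 surface of Artin invariant $2$, and is the generic fibre of a smooth projective family $\X\to\P^1_{\F_{p^2}}$.

\begin{theon}\label{main}
For every prime $p\geq5$, the K3 surface $X$ over $k=\F_{p^2}(t)$ satisfies weak approximation:
\[\overline{X(k)}=X({\bf A}_k)^{\Br}=X({\bf A}_k)\neq\emptyset.\]
More precisely, there is a point $O\in X(k)$ whose orbit under $\Aut(X)$ is dense in $X({\bf A}_k)$.
\end{theon}

We know of no earlier example of a K3 surface over a global function field whose rational points are dense in a non-empty Brauer--Manin set. The theorem implies that no place of $k$ is relevant to the Brauer--Manin obstruction for $X$, although almost all are potentially relevant. In terms of the model $\X$ it gives the following.

\begin{corn}\label{sections}
Let $D\subset\P^1_{\F_{p^2}}$ be a finite closed subscheme, not necessarily reduced. Every section of $\X$ over $D$ extends to a section over $\P^1$. If $D$ is disjoint from $\P^1(\F_{p^2})$, then $\Aut(X)$ acts transitively on $\X(D)$.
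\end{corn}

The second assertion is an analogue of the strong approximation conjecture for the Markoff surface studied by Bourgain, Gamburd and Sarnak \cite{BGS}. For the corresponding problem on K3 surfaces, see \cite{FLST}. Together with Valloni's theorem, Theorem \ref{main} also shows how completely weak approximation can be destroyed by an inseparable extension.

\begin{corn}\label{ext}
Let $L/k$ be a finite extension. If $L/k$ is separable, then $X(L)$ is dense in $X(L_w)$ for a set of places $w$ of Dirichlet density one. If $t\in L^{p^2}$, then $X(L)$ is nowhere dense in $X(L_w)$ for every $w$.
\end{corn}

In characteristic zero one passes from points over the residue field to local points by using that $E(\Q_\ell)$ is topologically finitely generated, or by using $\ell$-adic flows as in \cite{Ja}. Neither tool is available here; compare \cite[Remark 1.11]{KNS}. Our substitute is a smooth rational curve $R_0\subset X$ whose stabiliser in $\Aut(X)$ is transitive on $R_0(k)$. Weak approximation on the translates of $R_0$ then allows us to move a point of the orbit at one place while hardly moving it at finitely many others. The places of superspecial reduction need a further argument, because there some automorphisms of $X$ do not extend to $\X$. We show that certain of these automorphisms expand small arcs, and deduce density from this expansion.

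Two of the underlying ideas have earlier sources. Bogomolov and Tschinkel \cite{BT} use endomorphisms of abelian surfaces to find rational curves through given points of Kummer surfaces over finite fields. Dinh and Oguiso \cite{DO,Og} exploit the action of automorphisms of a Kummer surface on a rational curve, in order to construct automorphism groups that are not finitely generated. The family $\X$ appears in work of Schr\"oer \cite{Sch}.

Section \ref{s1} describes $\X$ and the automorphisms that we need. In Section \ref{s2} we prove transitivity on $R_0(k)$. Section \ref{s3} gives a criterion for an orbit closure to contain residue discs, and Section \ref{s4} treats the superspecial places. The main results are proved in Section \ref{s5}.

\section{The Moret-Bailly pencil}\label{s1}

Throughout, $p\geq5$, $\F=\F_{p^2}$ and $k=\F(t)$. For a place $v$ of $k$ we write $k_v$, $\O_v$ and $\F_v$ for the completion, its ring of integers and its residue field, and $\pi$ for a uniformiser. Let $\Sigma=\P^1(\F)$ be the set of the $p^2+1$ places of degree one.

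We regard $E$ as a curve over $\F$. The ring $\Lambda=\End(E)=\End(E_{\overline\F})$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. It contains the Frobenius isogeny $F$, with $F^2=-p$, and its action on $\Lie E$ identifies $\Lambda/F\Lambda$ with $\F$.

Identify $\P^1$ with the space of lines in $\Lie E^2$. Let $\mathcal H\subset E^2[F]\times\P^1$ be the subgroup scheme whose Lie algebra is the tautological line bundle, and let $\A=(E^2\times\P^1)/\mathcal H$. There are isogenies of degree $p$
\[E^2\times\P^1\xrightarrow{\ \phi\ }\A\xrightarrow{\ \psi\ }E^2\times\P^1,\qquad \psi\phi=F.\]
The generic fibre of $\A$ is $A$, and the group scheme $\A[2]$ is constant. Blowing up $\A[2]$ and dividing by $\pm1$ gives $\X$. We use the following known facts.

\begin{itemize}
\item[(F1)] A geometric fibre $\A_s$ is superspecial, or equivalently has zero $p$-th power map on its Lie algebra, if and only if $s\in\Sigma$. Every other geometric fibre, including the generic one, contains a unique copy of $\alpha_p$. In that case $\Pic(\X_s)$ has rank $22$ and discriminant $-p^4$. See \cite{Oo}, \cite{KO} and \cite[\S7]{Ogus}.
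\item[(F2)] There is a symmetric relative divisor $\C\subset\A$ defining a principal polarisation, whose pullback $\mu$ to $E^2$ has kernel $E^2[F]$. The family $\C\to\P^1$ has exactly $5p-5$ singular fibres, each a union of two elliptic curves meeting transversally in one point. The other fibres are smooth of genus $2$. See \cite{MB}, \cite{KO}.
\item[(F3)] The reduced supersingular locus in the moduli stack of principally polarised abelian surfaces has pure dimension one, and is smooth away from the superspecial points. See \cite[p.~193]{Ko}, \cite{KO}.
\end{itemize}

The divisor in (F2) is defined over $\F$. Indeed, so is $\mu$, and the sixteen symmetric divisors defining the polarisation are distinguished by the points of $A[2]$ that they contain.

\begin{lem}\label{lie}
The image $\mathcal N\subset\Lie\A$ of $d\phi$ is a subbundle isomorphic to $\O(1)$, and $d\psi$ identifies $(\Lie\A)/\mathcal N$ with $\Lie\mathcal H^{(p)}\cong\O(-p)$. The $p$-th power map on $\Lie\A$ kills $\mathcal N$, takes values in $\mathcal N$, and vanishes to order exactly one at each point of $\Sigma$.
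\end{lem}

\begin{proof}
The maps $d\phi$ and $d\psi$ have constant rank one. The composites $\psi\phi$ and $\phi^{(p)}\psi$ are relative Frobenius morphisms, so have zero differential. This proves the first assertion. The $p$-th power map commutes with $d\phi$ and $d\psi$ and is zero on $\Lie E^2$. It is therefore given by a linear map $\O(-p^2)\to\O(1)$. By (F1) this map is non-zero and has $p^2+1$ distinct zeros, which must be simple.
\end{proof}

For $a\in A[2]$ let $R_a\subset X$ be the corresponding exceptional curve, and let $\tau_a\in\Aut(X)$ be induced by translation by $a$. We denote a curve on $X$ and its closure in $\X$ by the same letter. The curve $R_0$ is the space of lines in $\Lie A$. We define
\[O\in R_0(k)\]
to be the point given by $\mathcal N$. It is fixed by the group $\Aut(A)$ of automorphisms of the abelian variety $A$, since it is spanned by the image of the $p$-th power map.

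Let $\SL_2(\Lambda)$ be the group of matrices of reduced norm one. Its elements which are scalar modulo $F$ preserve $\mathcal H$, and so act on $A$. This applies in particular to
\[\Delta=\{g\in\SL_2(\Lambda):g\equiv1\bmod p\}.\]

\begin{lem}\label{aut}
{\rm(i)} The group $\Delta$ acts trivially on $\Lie\A$. For every $m$ prime to $p$, it acts transitively on the points of exact order $m$ in each geometric fibre of $\A$.

{\rm(ii)} Some element of $\Aut(A)$ acts on the tangent line of $R_0$ at $O$ by a scalar in $\F\setminus\F_p$.

{\rm(iii)} Let $v$ be any place. The elements of $\Aut(A)$ that are trivial on $A[2]$ and unipotent on $\Lie A$ act by translations on the reduction of the affine line $R_0\setminus\{O\}$ at $v$. These translations include a non-zero $\F$-vector space.
\end{lem}

\begin{proof}
For $h\in M_2(\Lambda)$, the endomorphism $1+hF$ of $E^2$ induces $1+\phi h\psi$ on $\A$. If $1+hF\in\Delta$, then $dh=0$, so it acts trivially on $\Lie\A$. By strong approximation \cite[Theorem 7.12]{PR}, the group $\SL_2(\Lambda)$ is dense in
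\[\SL_2(\Lambda\otimes\Z_p)\times\prod_{\ell\neq p}\SL(T_\ell E^2).\]
Thus $\Delta$ surjects onto $\SL_4(\Z/m)$, proving (i).

Let $\zeta\in\F^\times$ have order $p+1$. It lifts to an element of reduced norm one in $\Lambda\otimes\Z_p$, so some $g\in\SL_2(\Lambda)$ reduces to the scalar $\zeta$ modulo $F$. Then $g$ acts by $\zeta$ on $\mathcal N$ and by $\zeta^p$ on the quotient. Since $p\geq5$, we have $\zeta^{p-1}=\zeta^{-2}\notin\F_p$. This proves (ii).

For (iii), take $1+hF$, where $h$ has one off-diagonal entry $\beta\in2\Lambda$ and all other entries zero. The differential $d\beta$ takes all values in $\F$. If $d\beta\neq0$, then by Lemma \ref{lie} the map $d\phi\,dh\,d\psi$ vanishes only at $t=0$ for one position of the entry, and only at $t=\infty$ for the other.
\end{proof}

Put $\Gamma=\Aut(X)$, the group of $k$-automorphisms. An element of $\Gamma$ is {\em regular at $v$} if it extends to an automorphism of $\X_{\O_v}$. The $\tau_a$ and the elements of $\Aut(A)$ are regular everywhere.

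\begin{lem}\label{regular}
We have $\Pic(X)=\Pic(X_{\bar k})$. Every element of $\Gamma$ is regular at every $v\notin\Sigma$.
\end{lem}

\begin{proof}
Both $A$ and $A^\vee$ are $k$-isogenous to $E^2$, so all geometric homomorphisms $A\to A^\vee$ are defined over $k$. So are the curves $R_a$. Hence the \'etale Picard scheme of $X$ is constant. The first assertion follows because $X(k)\neq\emptyset$.

Let $v\notin\Sigma$. By (F1), specialisation identifies $\Pic(X)$ with the geometric Picard group of $\X_v$. If $r$ is the class of a $(-2)$-curve on the geometric special fibre, then $r$ or $-r$ is effective on $X$ by Riemann--Roch. It must be $r$, because effectivity is preserved by specialisation. Thus every ample class on $X$ has positive degree on all such curves, and so is ample on $\X_v$. As $\X_v$ is not ruled, the result follows from \cite[Theorem 2]{MM}.
\end{proof}

The group $\SL_2(\Lambda)$ acts compatibly on $\A$ and on $\P^1$. We call the generic fibre $C$ of any transform $\C$ of the divisor in (F2) a {\em theta curve}. Let $\Sigma_C$ be the set of places where $\C$ has a singular fibre. At such a place the fibre of $\A$ is a product of elliptic curves. Since $0<5p-5<p^2+1$, we have
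\[\emptyset\neq\Sigma_C\subsetneq\Sigma.\]
The elementary matrices induce $\PSL_2(\F)$ on $\P^1$, and this group is doubly transitive on $\Sigma$. Therefore:
\begin{equation}\label{choice}
\text{for distinct $v,w\in\Sigma$ there is a theta curve $C$ with $v\notin\Sigma_C$, $w\in\Sigma_C$.}
\end{equation}

The Weierstrass points $W_1,\ldots,W_6$ of $C$ are the points of $C\cap A[2]$. The Gauss map identifies $C/\pm1$ with $R_0$. Let $\lambda_i\in R_0(k)$ be the image of $W_i$, and let $s_{ij}$ be the involution of $R_0$ with fixed points $\lambda_i$ and $\lambda_j$. A general point of $A$ can be written as $P+Q$ for a unique unordered pair of points of $C$. Define
\[\iota_C\colon\ \pm(P+Q)\longmapsto\pm(P-Q).\]
This is the classical involution given by projecting the Kummer quartic from a node, see \cite{Ke}.

\begin{lem}\label{proj}
The map $\iota=\iota_C$ is an automorphism of $X$, regular at every $v\notin\Sigma_C$. The following statements hold on $X$ and on the fibres $\X_v$ with $v\notin\Sigma_C$.

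{\rm(i)} If $a=W_i+W_j\neq0$, then $\iota R_a=R_a$, and $\tau_a\iota\tau_a$ acts on $R_0$ as $s_{ij}$.

{\rm(ii)} The curve $\iota R_0$ is disjoint from $R_a$ for $a\neq0$. It meets $R_0$ transversally, exactly in the six points $\lambda_i$, and these points are fixed by $\iota$.
\end{lem}

\begin{proof}
We work over $\P^1\setminus\Sigma_C$. The sum map $\Sym^2\C\to\A$ is the blow-up of the zero section. So $\X$ is the blow-up of $(\Sym^2\C)/\pm1$ along its fifteen singular sections $\{W_i,W_j\}$, which correspond to the non-zero points of $A[2]$. The map $(P,Q)\mapsto(P,-Q)$ induces an involution of this quotient fixing the singular sections, and hence an involution of $\X$.

For $i\neq j$ the sum map is \'etale at $(W_i,W_j)$. There $(P,Q)\mapsto(P,-Q)$ has eigenvalues $1$ and $-1$ on the lines $\lambda_i$ and $\lambda_j$. This gives (i). The curves $R_0$ and $\iota R_0$ are the images of $\{Q=-P\}$ and $\{Q=P\}$, which meet only at the points $(W_i,W_i)$. If $u$ is an odd local parameter at $W_i$, then $(u(P)+u(Q))^2$ and $(u(P)-u(Q))^2$ are local coordinates on $\X$ that cut out the two curves. This gives (ii).
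\end{proof}

\section{Transitivity on a rational curve}\label{s2}

Let $G\subset\Aut(R_0)$ be the image of the stabiliser of $R_0$ in $\Gamma$. For a theta curve $C$, let $G_C\subset G$ be generated by the $s_{ij}$. Number the Weierstrass points so that $\lambda_6\neq O$, and put $\infty_C=\lambda_6$. Let $x$ be the coordinate on $R_0$ in which $(\lambda_4,\lambda_5,\lambda_6)=(1,0,\infty)$. It identifies $R_0$ with $\P^1$ over $\O_v$ for all $v\notin\Sigma_C$. Put
\[B_C=\F_p\big[(\lambda_i-\lambda_j)^{\pm1}:1\leq i<j\leq5\big]\subset k,\]
and let $k_C$ be the field of fractions of $B_C$. The {\em multiplier} of an automorphism of $R_0$ at a fixed point is its derivative at that point.

\begin{lem}\label{elementary}
The group $G_C$ contains $x\mapsto-1/x$, the maps $x\mapsto(\lambda_i-\lambda_j)^2x$ for $i<j\leq5$, and the translations by all elements of $B_C$.
\end{lem}

\begin{proof}
The product $s_{i6}s_{56}$ is translation by $2\lambda_i$, so $G_C$ contains translation by $\lambda_i$. In the coordinate $y=(x-\lambda_i)/(\lambda_j-\lambda_i)$, the products $s_{j6}s_{i6}$ and $s_{i6}s_{ij}$ are $y\mapsto y+2$ and $y\mapsto y/(1-2y)$. They generate $\PSL_2(\F_p)$, which contains $y\mapsto-1/y$. Conjugating by a translation, we find $x\mapsto-(\lambda_i-\lambda_j)^2/x$ in $G_C$. This gives the first two assertions.

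The group of translations in $G_C$ contains $1$, and is a module over the ring generated by the $(\lambda_i-\lambda_j)^{\pm2}$. This ring is $B_C$, because $2\lambda_i=\lambda_i^2-(\lambda_i-1)^2+1$.
\end{proof}

\begin{lem}\label{ring}
{\rm(i)} If $w\in\Sigma_C$, then some $\lambda_i-\lambda_j$ is not a unit at $w$.

{\rm(ii)} If $v\in\Sigma\setminus\Sigma_C$, then $B_C$ contains a uniformiser at $v$.

{\rm(iii)} If $v\notin\Sigma$, then the localisation of $B_C$ at the centre of $v$ is a discrete valuation ring.

{\rm(iv)} We have $x(O)\in k_C$ and $k_C\F=k$.
\end{lem}

\begin{proof}
The curve $C$ is a quadratic twist of the base change to $k$ of the curve $y^2=\prod_{i\leq5}(x-\lambda_i)$ over $k_C$.

(i) Otherwise $C$ has potentially good reduction at $w$, whereas the stable curve $\C$ has a singular fibre there.

(ii) If all $\lambda_i$ were constant modulo $\pi^2$, then $\C$ and its Jacobian $\A$ would be constant modulo $\pi^2$. The $p$-th power map would then vanish modulo $\pi^2$, contrary to Lemma \ref{lie}. As $\F_v=\F$, some $\lambda_i^{p^2}-\lambda_i$ is a uniformiser.

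(iii) The spectrum of $B_C$ is a closed integral curve in the moduli space $\mathcal M_{0,6}$ over $\F_p$, contained in the supersingular locus. The above hyperelliptic equation defines an \'etale morphism from $\mathcal M_{0,6}$ to the moduli stack of principally polarised abelian surfaces. Now apply (F1) and (F3).

(iv) The line spanned by the image of the $p$-th power map on the Lie algebra of the Jacobian is defined over $k_C$, so $x(O)\in k_C$. The extension $k/k_C\F$ is finite and separable by (ii). It remains to show that $(\lambda_1,\lambda_2,\lambda_3)$ is injective on $\P^1(\overline\F)\setminus\Sigma$.

Suppose that it takes the same value at $s$ and $s'$. We obtain an isomorphism $\C_s\to\C_{s'}$ respecting the numbering of the Weierstrass points. This gives an isomorphism $\beta\colon\A_s\to\A_{s'}$ respecting the polarisations and the identifications of the $2$-torsion with $E^2[2]$. It preserves $\ker\psi$, the unique copy of $\alpha_p$. Hence $\psi_{s'}\beta=g'\psi_s$ for some $g'\in\Aut(E^2)$. Then $g=F^{-1}g'F\in\Aut(E^2)$ satisfies $\beta\phi_s=\phi_{s'}g$, so $g(s)=s'$.

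The automorphism $g$ preserves $\mu$, so has finite order, and $g\equiv1\bmod2$. Therefore $g^2=1$, and $(1\pm g)/2$ are self-adjoint idempotents in $\End(E^2)$. If $g\neq\pm1$, then $(E^2,\mu)$ is a product of two polarised elliptic curves. In that case $\ker\mu$, having order $p^2$, is the $p$-torsion of one of them. This is impossible, as $\ker\mu$ is killed by Frobenius. Thus $g=\pm1$ and $s=s'$.
\end{proof}

The next lemma combines the groups attached to different theta curves.

\begin{lem}\label{transfer}
Let $C$ and $C'$ be theta curves and let $w\in\Sigma_{C'}$. The group generated by $G_C$ and $G_{C'}$ contains an element fixing $\infty_C$ whose multiplier there is not a unit at $w$.
\end{lem}

\begin{proof}
Let $u_0=(\lambda_i-\lambda_j)^2$, and write $x(O)=a/b$ with $a,b\in B_C$. As $B_C/b$ is finite, we have $u_0^n\equiv1\bmod b$ for some $n\geq1$. By Lemma \ref{elementary}, the map
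\[x\longmapsto u_0^nx+(1-u_0^n)\,x(O)\]
lies in $G_C$. It fixes $O$ and $\infty_C$.

Apply this to both $C$ and $C'$, using Lemma \ref{ring}(i). In a coordinate $z$ with $z(O)=\infty$ and $z(\infty_C)=0$, we obtain elements $h(z)=uz$ of $G_C$ and $h'(z)=u'z+c$ of $G_{C'}$, where $u$ is non-constant and $w(u')\neq0$.

The commutator of $h$ and $h'$ is translation by $(u-1)c$. So $\langle h,h'\rangle$ contains all translations by $(u-1)cB'$, where $B'=\F_p[u^{\pm1},u'^{\pm1}]$. The ring $B'/(u-1)$ is finite, so $1+u'+\cdots+u'^{m-1}\in(u-1)B'$ for some $m\geq1$. Composing $h'^m$ with a translation gives $z\mapsto u'^mz$.
\end{proof}

\begin{prop}\label{transitive}
The group $G$ acts transitively on $R_0(k)$.
\end{prop}

\begin{proof}
Fix a theta curve $C$. Let $B\subset k$ be the ring generated by the multipliers at $\infty_C$ of the elements of $G$ fixing this point. Let $\O_\Sigma\subset k$ be the ring of functions regular outside $\Sigma$. By Lemmas \ref{regular} and \ref{elementary} we have $B_C\subset B\subset\O_\Sigma$, and $G$ contains the translations by $B$. By \eqref{choice} and Lemma \ref{transfer}, every place in $\Sigma$ is a pole of some element of $B$.

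We claim that $\O_\Sigma\cap k_C\subset B$. Let $\mathfrak m$ be a maximal ideal of $B$. It is non-zero, because the subfields of $\O_\Sigma$ are finite. So $B_{\mathfrak m}$ is dominated by the valuation ring of a place $v$ of $k$, and necessarily $v\notin\Sigma$. The ring $B_{\mathfrak m}$ contains the localisation of $B_C$ at the centre of $v$. By Lemma \ref{ring}(iii) this is the valuation ring of $v$ in $k_C$, which contains $\O_\Sigma\cap k_C$. Intersecting over all $\mathfrak m$ proves the claim.

Since $k_C\F=k$, the field $k_C$ has genus zero. Thus $k_C=\F'(s)$ with $\F'\subset\F$, and $k=\F(s)$. The pole of $s$ has degree one, so $\F'[s]\subset B$ by the claim. By the Euclidean algorithm, the translations by $\F'[s]$ and $x\mapsto-1/x$ generate a group which is transitive on $\P^1(k_C)$. In particular $O\in G\cdot\infty_C$.

Lemma \ref{aut}(ii) now shows that $\F\subset B$. Hence $\F[s]\subset B$, and a second application of the Euclidean algorithm gives transitivity on $\P^1(k)$.
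\end{proof}

We also need to know that one particular curve is a translate of $R_0$. Let $E_1,E_2\subset A$ be the images of the two factors of $E^2$. Over $\P^1\setminus\{0,\infty\}$ they extend to elliptic subschemes of $\A$, both with Lie algebra $\mathcal N$. Let $N,N'\subset X$ be the images of their strict transforms. These are smooth rational curves. For $v\notin\Sigma$, the curve $N$ is smooth over $\O_v$, and it meets $R_0$ transversally at $O$ in both fibres.

\begin{prop}\label{triangle}
There is $\gamma\in\Gamma$ with $\gamma R_0=N$.
\end{prop}

\begin{proof}
Let $\Phi$ be the class of a fibre of the genus one fibration $X\to(A/E_1)/\pm1$. Its reducible fibres are
\[2N_b+\sum_{a\in E_1[2]}R_{a+b},\qquad b\in E_2[2],\]
where $N_b=\tau_bN$. Since $E_1\cdot E_2=\deg\phi=p$, we have $N'\cdot\Phi=p$. Also $N'\cdot R_c$ is $1$ for $c\in E_2[2]$ and $0$ otherwise. Hence $N'\cdot N_b=(p-1)/2$.

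The intersection number of $\Phi$ with any curve on $X_{\bar k}$ is divisible by $p$. To see this, it suffices to show that every line bundle $L$ on $A_{\bar k}$ has degree divisible by $p$ on $E_1$. The composite of $\varphi_L\colon A\to A^\vee$ with $A^\vee\to E_1^\vee$ kills the image of the $p$-th power map on $\Lie A$, which spans $\Lie E_1$. So its restriction to $E_1$, which is multiplication by $\deg(L|_{E_1})$, has zero differential, as required.

Fix $a\in E_1[2]\setminus\{0\}$. Choose integers $0\leq m_b\leq(p-1)/2$, for $b\in E_2[2]$, with $m_0=(p-3)/2$ and $\sum m_b^2=np$ for some integer $n$. This is possible because every element of $\F_p$ is a sum of two squares. The class
\[D=N'-\sum_bm_bR_{a+b}+n\Phi\]
satisfies $D^2=-2$ and $D\cdot\Phi=p$. For $a'\in E_1[2]\setminus\{0,a\}$ we have
\[D\cdot R_b=1,\quad D\cdot R_{a+b}=2m_b,\quad D\cdot R_{a'+b}=0,\quad D\cdot N_b=\tfrac{p-1}2-m_b.\]
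In particular, $D$ has non-negative degree on every component of every fibre.

By Riemann--Roch, $D$ is effective. By the divisibility just proved, any effective representative over $\bar k$ has the form $D_0+V$, where $D_0$ is an integral curve and $V\geq0$ is supported in fibres. Then
\[-2\leq D_0^2=-2-2D\cdot V+V^2.\]
This forces $V^2=D\cdot V=0$. So $V$ is a rational combination of whole fibres, and then $V=0$. Thus $D$ is the class of a smooth rational curve, defined over $k$.

The curves $R_0$, $N$ and $D$ have pairwise intersection numbers $1$. Their sum is therefore a fibre, of type ${\rm I}_3$ or ${\rm IV}$, of an elliptic fibration on $X$. The curve $R_{a'}$ is a section meeting $N$. For $b\neq0$, the curve $R_b$ is a section meeting $D$. The translation taking the first section to the second lies in $\Gamma$ and permutes the three components cyclically.
\end{proof}

\section{Residue discs}\label{s3}

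A {\em residue disc} at $v$ is a fibre of the reduction map $X(k_v)\to\X(\F_v)$. A point of $\X(\F_v)$ is {\em exceptional} if it lies on some $R_a$, and we use the same word for its disc. A non-exceptional point is a Galois-stable pair $\pm\bar x$ of points of $\A_v(\overline\F)$. Their order is greater than $2$ and prime to $p$.

For $v\notin\Sigma$ put $\Gamma^v=\Gamma$. For $v\in\Sigma$ let $\Gamma^v\subset\Gamma$ be generated by $\Aut(A)$, the $\tau_a$, and the $\iota_C$ with $v\notin\Sigma_C$. In both cases all elements of $\Gamma^v$ are regular at $v$. Let $K_v$ be the inverse limit of the permutation groups induced by $\Gamma^v$ on the finite sets $\X(\O_v/\pi^n)$. It is a profinite group acting continuously on $X(k_v)$.

For $n\geq1$, the fibres of $\X(\O_v/\pi^{n+1})\to\X(\O_v/\pi^n)$ are affine spaces under tangent spaces of $\X_v$. An element of $K_v$ induces affine maps between these fibres. Their linear parts depend only on the underlying point of $\X(\F_v)$, and not on $n$. We call them its {\em derivatives}.

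\begin{lem}\label{disc}
Let $H\subset K_v$ be a closed subgroup and let $P\in X(k_v)$. Suppose that

{\rm(a)} the orbit $HP$ contains all $\O_v$-points of two curves through $P$, smooth over $\O_v$, whose reductions are transversal at the reduction $\bar P$ of $P$;

{\rm(b)} some $h\in H$ fixes a point of $HP$ and has derivative $-1$ there.

\noindent Then $HP$ is a union of residue discs.
\end{lem}

\begin{proof}
Conjugating $h$, we may assume that it fixes $P$. For $n\geq1$, let $H_n\subset H$ be the stabiliser of $P\bmod\pi^n$. It acts on the affine plane of lifts of this point modulo $\pi^{n+1}$. Taking $P$ as origin, identify this plane with $T_{\bar P}\X_v$. Then $h$ acts as $-1$.

Let $e$ be a vector tangent to either curve. By (a), some $g\in H_n$ sends $0$ to $e$. Then $ghg^{-1}h$ acts as translation by $2e$. Such translations generate all translations, so $H_n$ is transitive on the plane. By induction on $n$, the orbit $HP$ is dense in the disc of $P$. Being compact, it contains this disc. Finally, $H$ permutes the residue discs.
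\end{proof}

\begin{prop}\label{exceptional}
If $v\in\Sigma$, then $K_v\cdot R_0(k_v)$ contains every exceptional disc.
\end{prop}

\begin{proof}
Choose $C$ with $v\notin\Sigma_C$, and use its coordinate $x$ on $R_0$. Let $K'\subset K_v$ be the closure of the stabiliser of $R_0$ in $\Gamma^v$. Let $J\subset\SL_2(\O_v)$ be the closed subgroup of matrices whose action on $R_0(k_v)$ is induced by $K'$. We claim that $J=\SL_2(\O_v)$.

By Lemmas \ref{aut}(iii) and \ref{elementary}, the image of $J$ in $\SL_2(\F)$ contains $\SL_2(\F_p)$ and the full unipotent subgroup fixing $\bar O$. It therefore contains two distinct full unipotent subgroups, so is all of $\SL_2(\F)$. For $n\geq1$, the elements of $J$ congruent to $1$ modulo $\pi^n$ define an additive subgroup of $\mathfrak{sl}_2(\F)$, stable under conjugation. By Lemmas \ref{elementary} and \ref{ring}(ii), it contains a non-zero nilpotent matrix $e$. It then contains $c^2e$ for all $c\in\F$, hence $\F e$, and hence all of $\mathfrak{sl}_2(\F)$. This proves the claim.

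Put $P=\infty_C$. The orbit $K_vP$ contains $R_0(k_v)$ and $(\iota_CR_0)(k_v)$. So condition (a) of Lemma \ref{disc} holds by Lemma \ref{proj}(ii).

Let $i\in\F$ satisfy $i^2=-1$. It is a square in $\F$, so $x\mapsto ix$ and $x\mapsto-1/x$ both lift to $K'$. The commutator $h$ of their lifts fixes $P$ and acts on $R_0$ by $x\mapsto-x$. The determinant of the derivative, computed using a non-zero $2$-form on $\X_v$, is a character of $K_v$. So the derivative of $h$ at $\bar P$ has determinant $1$ and an eigenvalue $-1$. Thus $h^p$ satisfies (b).

By Lemma \ref{disc}, the orbit $K_vP$ contains all discs along $R_0$. Applying the $\tau_a$ finishes the proof.
\end{proof}

\section{The superspecial places}\label{s4}

Let $\Gamma^0\subset\Gamma$ be generated by $\Aut(A)$, the $\tau_a$, and all the $\iota_C$. In this section we prove the following.

\begin{prop}\label{superspecial}
Let $v\in\Sigma$. A closed $\Gamma^0$-stable subset of $X(k_v)$ that contains $R_0(k_v)$ is equal to $X(k_v)$.
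\end{prop}

We work over $\O=\O_v=\F[[\pi]]$, and this time choose a theta curve $C$ with $v\in\Sigma_C$. The node of $\C_v$ is a $2$-torsion point. Translating $\C$ by a point of $A[2]$ does not change $\iota=\iota_C$. We may therefore assume that
\[\C_v=E'\cup E'',\qquad\A_v=E'\times E'',\]
for elliptic subgroups $E'$ and $E''$. These are defined over $\F$, since the Frobenius endomorphism of $\A_v$ is a scalar.

\begin{lem}\label{node}
The scheme $\C_\O$ is regular.
\end{lem}

\begin{proof}
Otherwise its completed local equation at the node is $xy=\pi^e$ with $e\geq2$. Modulo $\pi^2$, the curve $\C$ is then a union of two smooth curves of genus one meeting along a section. So $\A$ is a product of two elliptic curves modulo $\pi^2$.

By Lemma \ref{lie}, the $p$-th power map modulo $\pi^2$ is $\pi\nu$, where $\nu$ is a non-zero $p$-linear endomorphism of $\Lie\A_v$ with $\nu^2=0$. But $\nu$ preserves both lines $\Lie E'$ and $\Lie E''$, so $\nu^2=0$ forces $\nu=0$. This is a contradiction.
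\end{proof}

The unramified quadratic twist of $(\A_\O,\C_\O)$ gives the same $\X_\O$ and the same $\iota$, and also carries an action of $\Delta$. For the rest of this section we allow $\A$ and $\C$ to denote either twist. Then the Frobenius endomorphism of $\A_v$ is $\varphi=\pm p$. Every non-exceptional disc of $X(k_v)$ is identified with a residue disc of $\A(\O)$, for one of the two twists.

Let $\bar x\in E'(\F)$ with $2\bar x\neq0$. Choose \'etale coordinates $x_1,x_2$ over $\O$ on an affine neighbourhood of $\bar x$ in $\A$. We require that $\bar x$ be their only common zero on the special fibre, and that $dx_2$ kill $T_{\bar x}E'$. Adjoining $y_i=x_i/\pi$ gives a smooth $\O$-scheme $\mathcal S\to\A$. Its special fibre is the affine plane with coordinates $y_1,y_2$, and $\mathcal S(\O)$ is the residue disc of $\bar x$.

Let $\Pi\cong\P^1$ be the linear system of the divisor $(\bar x)+(0)$ on $E'$. Define
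\[\rho\colon\Pi\longrightarrow\A_v/\pm1,\qquad(P)+(\bar x-P)\longmapsto\pm(2P-\bar x).\]
Since $p\neq2$, the differential of $\rho$ is non-zero wherever $2P-\bar x\notin E'[2]$.

\begin{lem}\label{expand}
The rational map $\mathcal S\dashrightarrow\A/\pm1$ induced by $\iota$ is defined along the special fibre. Its restriction to that fibre is $(y_1,y_2)\mapsto\rho(j(y_2))$, for an $\F$-isomorphism $j\colon\mathbb A^1\to\Pi\setminus\{(\bar x)+(0)\}$.
\end{lem}

\begin{proof}
Let $\theta$ be a section of a line bundle on $\A$ with divisor $\C$. On $\A_v$ it is a product $\theta'\theta''$ of sections on $E'$ and $E''$, each with divisor $(0)$. Consider the section $\theta(x-P)$ on $\C\times_\O\mathcal S$, where $P\in\C$ and $x\in\mathcal S$. It vanishes on $E'\times\mathcal S_v$. By Lemma \ref{node}, $E'$ is a Cartier divisor on $\C$, with $E'\cdot E''=1$ and $E'^2=-1$. Let $\epsilon$ be the canonical section of $\O_\C(E')$, and put
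\[\sigma=\theta(x-P)/\epsilon.\]

On $E''\times\mathcal S_v$, the sections $\theta(x-P)$ and $\epsilon$ both have divisor $\{0\}\times\mathcal S_v$. So $\sigma$ has no zero there. On $E'\times\mathcal S_v$, it is a section of a line bundle pulled back from a line bundle of degree $1-E'^2=2$ on $E'$. It follows that, over a neighbourhood of $\mathcal S_v$, the zero scheme of $\sigma$ is a relative divisor $(P)+(Q)$ of degree $2$ in the smooth locus of $\C$.

Generically this divisor is $C\cap(x-C)$. Thus $P+Q=x$ generically, and hence everywhere. The map induced by $\iota$ is the morphism $\pm(P-Q)$. On $\mathcal S_v$ it is the composite of $\rho$ with the map ${\rm div}(\sigma)\colon\mathcal S_v\to\Pi$.

To compute the latter, work locally near a point of $E'\setminus\{0\}$, where $\epsilon$ is $\pi$ times a unit. In a local trivialisation, write
\[\theta(x-P)\equiv f_0(P)+x_1f_1(P)+x_2f_2(P)\mod(x_1,x_2)^2.\]
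Here $f_0$ and $f_1$ vanish on $E'$, while $f_2$ restricts to a non-zero multiple of $\theta'(\bar x-P)$. Substituting $x_i=\pi y_i$ and dividing by $\epsilon$ gives
\[\sigma|_{E'\times\mathcal S_v}=\sigma_0+y_2\sigma_2,\]
where $\sigma_0$ and $\sigma_2$ are sections on $E'$, and $\sigma_2\neq0$ vanishes at $\bar x$. Their divisors lie in $\Pi$, so ${\rm div}(\sigma_2)=(\bar x)+(0)$. Since $\sigma$ does not vanish at $0$, the two sections are linearly independent. The lemma follows.
\end{proof}

\begin{lem}\label{hit}
There is a member of $\Pi(\F)$, different from $(\bar x)+(0)$, which $\rho$ maps to a $2$-torsion point.
\end{lem}

\begin{proof}
Choose $P_0\in E'(\overline\F)$ with $2P_0=\bar x$. Then $c=(\varphi-1)P_0$ lies in $E'[2]$. Choose $T\in E'(\overline\F)$ with $2T=c$, and put $P=P_0+T$. We have $2P-\bar x=c$. As $\varphi\equiv\pm1\bmod4$, the point $\varphi P=P_0+2T\pm T$ equals $\bar x-P$ or $P$. So $(P)+(\bar x-P)$ is defined over $\F$. It differs from $(\bar x)+(0)$, whose image is $\pm\bar x$.
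\end{proof}

\begin{proof}[Proof of Proposition \ref{superspecial}]
Let $U$ be the complement of the given subset. It is open and $\Gamma^0$-stable. By Proposition \ref{exceptional}, it meets no exceptional disc. Suppose that $U\neq\emptyset$.

Let $\O\langle z\rangle$ be the $\pi$-adic completion of $\O[z]$. By an {\em arc of level $n\geq1$} on a smooth $\O$-scheme we mean a morphism $\xi$ from the formal spectrum of $\O\langle z\rangle$ which is constant modulo $\pi$, and which in \'etale coordinates satisfies
\[\xi(z)\equiv\xi(0)+\pi^nz\,e\mod\pi^{n+1}\]
for a non-zero tangent vector $e$ of the special fibre. A morphism whose differential does not kill $e$ transforms $\xi$ into an arc of the same level.

We say that an arc on $\X$ lies in $U$ if $\xi(z)\in U$ for all $z\in\O$. Such arcs exist because $U$ is open. Choose one of minimal level $n$.

Its reduction is non-exceptional, so it lifts to an arc on one of the twists $\A$, with reduction $\bar x\in\A(\F)$ and direction $e\in\Lie\A_v$. Interchanging $E'$ and $E''$ if necessary, we may assume that $e\notin\Lie E'$. By Lemma \ref{aut}(i), an element of $\Delta$ moves $\bar x$ into $E'$ without changing $e$. So we may also assume that $\bar x\in E'$. The arc then lifts to $\mathcal S$, and its coordinates satisfy
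\[y_i(z)\equiv y_i(0)+\pi^{n-1}z\,e_i\mod\pi^n,\qquad e_2\neq0.\]

Suppose that $n\geq2$. Then this is an arc of level $n-1$ on $\mathcal S$. The point $\iota\xi(0)$ lies in $U$, so its reduction is non-exceptional. Near this reduction $\X$ coincides with $\A/\pm1$, and at its preimages $\rho$ has non-zero differential. By Lemma \ref{expand}, $\iota\xi$ is an arc of level $n-1$ lying in $U$. This contradicts minimality.

Thus $n=1$. Then $y_2(z)\bmod\pi$ takes every value in $\F$ as $z$ runs over $\O$. By Lemmas \ref{expand} and \ref{hit}, some $\iota\xi(z)\in U$ has exceptional reduction. This is again a contradiction.
\end{proof}

\section{Proof of the main results}\label{s5}

Let $\Omega=\Gamma\cdot O\subset X(k)$, and let $\mathcal R$ be the set of curves $\gamma R_0$ for $\gamma\in\Gamma$. By Proposition \ref{transitive}, we have $R(k)\subset\Omega$ for every $R\in\mathcal R$. By Proposition \ref{triangle}, the set $\mathcal R$ contains $\delta N$ for all $\delta\in\Delta$. Each of these curves passes through $O$. By Lemma \ref{aut}(i), for every $a\in A[2]$ one of them also passes through $\tau_aO\in R_a(k)$.

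Fix a finite set of places $S$ and a place $v\notin S$. Put $X_S=\prod_{w\in S}X(k_w)$, and let $Z$ be the closure of $\Omega$ in $X_S\times X(k_v)$. For $P\in\Omega$, viewed as a point of $X_S$, define the closed set
\[Y_P=\{y\in X(k_v):(P,y)\in Z\}.\]
We have $Y_{\gamma P}=\gamma Y_P$ for all $\gamma\in\Gamma$. Weak approximation for the projective line gives
\begin{equation}\label{curves}
R(k_v)\subset Y_P\qquad\text{whenever $R\in\mathcal R$ and $P\in R(k)$.}
\end{equation}

\begin{prop}\label{stepone}
If $S\cup\{v\}\subset\Sigma$, then $Y_O=X(k_v)$.
\end{prop}

\begin{proof}
We first show that $Y_P$ is independent of $P\in R_0(k)$. This is clear if $S$ is empty, so suppose that it is not.

Choose $C$ with $v\notin\Sigma_C$. By \eqref{choice} and Lemma \ref{transfer}, for each $w\in S$ there is an element of $\Gamma^v$ that preserves $R_0$ and acts on it by $x\mapsto u_wx+c_w$, with $w(u_w)<0$. Translation by $1$ also lifts to $\Gamma^v$. Hence so does translation by every element of $\F_p[u_w:w\in S]$. This ring contains an element $b$ with a pole at every place of $S$: take $b=\sum_wu_w^{n_w}$ with sufficiently rapidly increasing exponents.

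Let $\gamma_n\in\Gamma^v$ lift translation by $b^n$. By compactness, a subsequence $\gamma_{n_j}$ converges in $K_v$. The elements $\eta_j=\gamma_{n_j}^{-1}\gamma_{n_{j+1}}$ then tend to $1$ in $K_v$. They act on $R_0$ as translations by $b^{n_{j+1}}-b^{n_j}$, and these numbers tend to infinity at every place of $S$. For $P\in R_0(k)$ and $y\in Y_P$, we therefore have
\[\eta_j(P,y)\longrightarrow(\infty_C,y).\]
Thus $Y_P\subset Y_{\infty_C}$. Applying the stabiliser of $R_0$, which is transitive on $R_0(k)$, gives $Y_P\subset Y_Q$ for all $P,Q\in R_0(k)$.

For every $R\in\mathcal R$, the sets $Y_P$ with $P\in R(k)$ consequently have a common value $Y_R$. We have $Y_{\gamma R}=\gamma Y_R$, and $Y_R=Y_{R'}$ whenever $R$ and $R'$ share a $k$-point. Now $\Aut(A)$ preserves $R_0$, and each $\iota_CR_0$ shares a $k$-point with $R_0$. Each $\tau_aR_0=R_a$ is joined to $R_0$ by some $\delta N$. So $Y_O=Y_{R_0}$ is $\Gamma^0$-stable. We conclude by \eqref{curves} and Proposition \ref{superspecial}.
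\end{proof}

\begin{prop}\label{steptwo}
If $v\notin\Sigma$, then $Y_O=X(k_v)$ for every finite set $S$ not containing $v$.
\end{prop}

\begin{proof}
Here the whole of $\Gamma$ maps to $K_v$. Let $\widetilde Z$ be the closure of $\{(\gamma O,\gamma):\gamma\in\Gamma\}$ in $X_S\times K_v$, and put
\[H=\{h\in K_v:(O,h)\in\widetilde Z\}.\]
Let $h,h'\in H$, and choose $\gamma_n$ with $(\gamma_nO,\gamma_n)\to(O,h)$. The points $(\gamma_nO,\gamma_nh')$ lie in $\widetilde Z$ and tend to $(O,hh')$. So $H$ is a closed submonoid of a profinite group, and hence a subgroup. It contains the image of the stabiliser $\Gamma_O$ of $O$. By compactness,
\[Y_O=H\cdot O.\]

We apply Lemma \ref{disc} to this orbit. Condition (a) holds for the curves $R_0$ and $N$ by \eqref{curves}. For (b), let $x$ be a geometric point of order $4$ on $E_1$. Since $p\equiv\pm1\bmod4$, the point $\pm x$ lies in $N(k)\subset Y_O$. By Lemma \ref{aut}(i), some $\delta\in\Delta\subset\Gamma_O$ sends $x$ to $-x$. On $X$ it coincides with $-\delta$, which fixes $x$ and has derivative $-1$. Therefore $Y_O$ is a union of residue discs.

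Let $M\subset\X(\F_v)$ be the set of points whose discs are not contained in $Y_O$. It is $\Gamma_O$-stable, and we must show that it is empty. By \eqref{curves} and Hensel's lemma, $M$ is disjoint from $R_0$ and from all the curves $\delta N$. By Lemma \ref{aut}(i), these curves contain every non-exceptional point. Hence
\[M\subset\bigcup_{b\neq0}R_b(\F_v),\]
and $M$ does not contain the reduction of any $\tau_bO$.

Let $b\in A[2]\setminus\{0\}$. By Lemma \ref{aut}(iii), if $M\cap R_b$ is non-empty, then it has at least $p^2$ elements. To bound it from above, choose $a\in A[2]\setminus\{0,b\}$ and a theta curve $C$, and put $\iota_a=\tau_a\iota_C\tau_a$. By Lemma \ref{proj}, the involution $\iota_a$ preserves $R_0$ and $R_b$, and the reduction of $\iota_aR_a$ has exactly six exceptional points.

The group $\Delta$ fixes $R_0$ pointwise, so $\iota_a\Delta\iota_a\subset\Gamma_O$. Thus $\iota_aM$ is $\Delta$-stable. Since some element of $\Delta$ sends $R_b$ to $R_a$, we obtain
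\[|M\cap R_b|=|\iota_aM\cap R_b|=|\iota_aM\cap R_a|=|M\cap\iota_aR_a|\leq6<p^2.\]
So $M\cap R_b$ is empty for every $b$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the places as $v_1,v_2,\ldots$, beginning with those in $\Sigma$. We show by induction on $r\geq0$ that $\Omega$ is dense in $X_S$ for $S=\{v_1,\ldots,v_r\}$. The case $r=0$ is trivial.

Assume the assertion for $r$, and put $v=v_{r+1}$. By Proposition \ref{stepone} or Proposition \ref{steptwo}, we have $Y_O=X(k_v)$. Hence $Y_P=X(k_v)$ for every $P\in\Omega$. The closed set $Z$ therefore contains $\Omega\times X(k_v)$, and so is equal to $X_S\times X(k_v)$. This completes the induction. Since $X({\bf A}_k)$ carries the product topology, $\Omega$ is dense in it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sections}]
As $\X$ is smooth and proper over $\P^1$, the adelic points with a given restriction to $D$ form a non-empty open set. By Theorem \ref{main}, this set meets $\Omega$. If $D$ is disjoint from $\Sigma$, then $\Gamma$ acts on $\X(D)$ by Lemma \ref{regular}, and the surjection $\Omega\to\X(D)$ is equivariant.
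\end{proof}

\begin{proof}[Proof of Corollary \ref{ext}]
If $L/k$ is separable, the places $w$ of $L$ that are unramified and of residue degree one over $k$ have Dirichlet density one. For these $L_w=k_v$, so already $X(k)$ is dense in $X(L_w)$.

If $t\in L^{p^2}$, then $X_L$ descends to $L^{p^2}$. Valloni's theorem \cite[Theorem 1.2]{V1} says that if a supersingular K3 surface of Artin invariant $\sigma$ over $L$ descends to $L^{p^\sigma}$, then the closure of its rational points has measure zero at every place. We apply this with $\sigma=2$.
\end{proof}

\begin{rem}
The proof does not cover $p=3$. In that case $5p-5=p^2+1$, so every theta curve degenerates at every superspecial place, and \eqref{choice} fails. Nor does it give weak approximation over proper finite separable extensions of $k$, since the orbit $\Omega$ consists of $k$-points.
\end{rem}

\end{document}
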